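\documentclass[11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand\blackslug{\hbox{\hskip 1pt \vrule width 4pt height 8pt depth 1.5pt \hskip 1pt}}
\newcommand\bbox{\hfill \quad \blackslug \bigbreak}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\par\medskip\noindent}

\title{Erd\H{o}s-Hajnal for 5-holes and for chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $C_5$-free graph $G$ with $n$ vertices satisfies
$$\max(\alpha(G),\omega(G))\ge n^{1/10}.$$
A polynomial bound was known, but only with an unspecified exponent derived from R\"odl's theorem. We also prove the Erd\H{o}s-Hajnal conjecture for every chain, that is, every graph whose vertices can be ordered so that each vertex has its predecessor as its only earlier neighbour or as its only earlier non-neighbour. This extends the recent proof of the conjecture for paths to a family with exponentially many members of each order.
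\end{abstract}

\section{Introduction}

Graphs are finite and simple. We write $|G|$ for the number of vertices of $G$, and $\alpha(G)$ and $\omega(G)$ for its stability number and clique number. A {\em copy} of $H$ in $G$ is an isomorphism from $H$ to an induced subgraph of $G$, and $G$ is {\em $H$-free} if there is none. A graph $H$ has the {\em Erd\H{o}s-Hajnal property} if for some $\tau>0$, every $H$-free graph $G$ has a clique or stable set of size at least $|G|^\tau$. Erd\H{o}s and Hajnal~\cite{EH} proposed the following.

\begin{thm}\label{conj}
{\bf Conjecture: }Every graph has the Erd\H{o}s-Hajnal property.
\end{thm}

For the five-vertex cycle $C_5$, Chudnovsky, Fox, Scott, Seymour and Spirkl~\cite{towards} obtained a clique or stable set of size $2^{\Omega(\sqrt{\log n\log\log n})}$, where $n=|G|$. That bound was later extended to all $H$ by Buci\'c, Nguyen, Scott and Seymour~\cite{loglog}. For $C_5$ itself, Chudnovsky, Scott, Seymour and Spirkl~\cite{fivehole} went further:

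\begin{thm}\label{known}
$C_5$ has the Erd\H{o}s-Hajnal property.
\end{thm}

Their proof begins by applying a theorem of R\"odl to pass to a very sparse or very dense subgraph. The resulting exponent is tiny, and we know of no explicit value in the literature. Our first result avoids R\"odl's theorem altogether.

\begin{thm}\label{main1}
Every $C_5$-free graph $G$ satisfies $\alpha(G)\omega(G)\ge |G|^{1/5}$, and consequently
$$\max(\alpha(G),\omega(G))\ge |G|^{1/10}.$$
\end{thm}

The exponent $1/10$ is within a factor $3.5$ of the best possible. Indeed, there are $n$-vertex graphs with no $C_5$ subgraph (and so with $\omega\le 4$) and with $\alpha\le n^{7/10+o(1)}$~\cite{cmmv}. Substituting the complement of such a graph for each of its vertices gives a $C_5$-free graph on $N=n^2$ vertices with $\max(\alpha,\omega)\le N^{7/20+o(1)}$.

Our second result gives new cases of \ref{conj}. By a theorem of Alon, Pach and Solymosi~\cite{aps}, the graphs that matter are the {\em prime} ones, those that cannot be built from smaller graphs by substitution. Since \ref{known}, the conjecture has been proved for the five-vertex path~\cite{nss7}, for an infinite family of prime graphs that have both a vertex of degree one and a vertex with only one non-neighbour~\cite{nss4}, and for some six-vertex graphs~\cite{hjz,tran}. Very recently it was proved for all paths, independently by Nguyen~\cite{nguyen} and by Huang, Zhou and Zhou~\cite{hzz}; a further independent proof, by a team at Google, is reported in~\cite{nguyen}. Nguyen also handles the subdivided claws $S_{1,2,t}$ with legs of lengths $1,2,t$, and the graphs $S'_{1,2,t}$ obtained from them by joining the neighbours of the centre on the first two legs.

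A graph is a {\em chain} if its vertices can be numbered $v_1,\ldots,v_h$ so that for $2\le i\le h$, the vertex $v_{i-1}$ is either the only neighbour or the only non-neighbour of $v_i$ in $\{v_1,\ldots,v_{i-1}\}$. We will prove:

\begin{thm}\label{main2}
Every chain has the Erd\H{o}s-Hajnal property.
\end{thm}

A path is a chain that always uses the first option, and $S_{1,2,t}$ and $S'_{1,2,t}$ are chains that use the second option for $v_4$ and never afterwards. In \ref{main2} the two options can be mixed arbitrarily. There are at least $2^{h-3}/h$ nonisomorphic chains with $h$ vertices, since the graph and the choice of $v_h$ determine the options used for $v_4,\ldots,v_h$. Chudnovsky, Kim, Oum and Seymour~\cite{ckos} showed that chains are one of the unavoidable families of induced subgraphs of large prime graphs, and that every chain with $h\ge5$ vertices contains a prime chain with $h-1$ vertices.

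Both proofs work with sets of vertices that are told apart, in both directions, by vertices outside them. We prove \ref{main1} in section 2, refining the argument of~\cite{fivehole}. The main new step towards \ref{main2} is \ref{separate}, a statement about arbitrary bipartite graphs, which in section 4 lets us remove the vertices of a chain one at a time. Section 5 adapts a Ramsey argument of~\cite{hzz} from paths to chains. Section 6 finishes the proof by the iterative sparsification method of~\cite{nss4,nss7}, in a form close to that of~\cite{hjz}.

These results fall short of \ref{conj}. In particular we do not settle the case $H=C_6$, or that of any prime graph properly containing $C_5$, and we do not determine the best exponent in \ref{main1}.

\section{The proof of \ref{main1}}

For a vertex $v$, let $N(v)$ be its set of neighbours, and let $M(v)$ be the set of all other vertices different from $v$. Two disjoint sets are {\em complete} if all edges between them are present, and {\em anticomplete} if none are. A {\em blockade} is a sequence of disjoint nonempty sets of vertices, its {\em blocks}. Its {\em length} is the number of blocks, and its {\em width} is the size of a smallest block. It is {\em complete} or {\em anticomplete} if every two of its blocks are.

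Let $C,Y$ be disjoint sets of vertices. Choose $c_1,c_2,\ldots\in C$ in turn, each with as many neighbours as possible in the part of $Y$ not yet covered, and let $P_j$ be the set of vertices of $Y$ newly covered by $c_j$. Stop when no more can be covered. We call $P_1,\ldots,P_k$ the {\em greedy pieces} of $Y$ from $C$; thus $|P_1|\ge\cdots\ge|P_k|>0$. Given $J\subseteq\{1,\ldots,k\}$ and $j\in J$, the {\em $J$-core} $D_j$ is the set of vertices of $P_j$ adjacent to no $c_i$ with $i\in J\setminus\{j\}$. So for distinct $i,j\in J$, the vertex $c_j$ is complete to $D_j$ and anticomplete to $D_i$. The next observation is the basis of the ``comb'' lemma of~\cite{fivehole}.

\begin{thm}\label{greedy}
Suppose that $|P_j|\le s$ for all $j\in J$. Then for each $j\in J$, the vertex $c_j$ has no neighbour in $P_i$ for $i>j$, and has at most $s-|P_j|$ neighbours in the union of the sets $P_i$ with $i\in J$ and $i<j$.
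\end{thm}
\Proof The first statement is clear. If $a=\min J$, then by the choice of $c_a$, the vertex $c_j$ has at most $|P_a|\le s$ neighbours in $P_a\cup\cdots\cup P_k$, and $|P_j|$ of them are in $P_j$. This proves \ref{greedy}.~\bbox

As in~\cite{fivehole}, $G$ is {\em $\tau$-critical} if $\alpha(G)\omega(G)<|G|^\tau$, and no proper induced subgraph satisfies the corresponding inequality. Write $\mu(S)=|S|/|G|$ for $S\subseteq V(G)$.

\begin{thm}\label{critical}
If $G$ is $\tau$-critical, then $\alpha(G[S])\ge\mu(S)^\tau\alpha(G)$ for all $S\subseteq V(G)$. Moreover, every complete or anticomplete blockade $(B_1,\ldots,B_k)$ satisfies $\sum_i\mu(B_i)^\tau\le1$.
\end{thm}
\Proof If $S\ne V(G)$ then $\alpha(G[S])\omega(G)\ge|S|^\tau\ge\mu(S)^\tau\alpha(G)\omega(G)$. This gives the first statement. The second follows by summing over the blocks, in $G$ or in its complement. This proves \ref{critical}.~\bbox

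\noindent{\bf Proof of \ref{main1}.}\ \ Let $\tau=1/5$, and suppose that $G$ is $C_5$-free and $\tau$-critical. Its complement has the same two properties. Let $n=|G|$. Since $G$ is neither complete nor edgeless, $n>4^5=1024$. Put $R=3.64/16=0.2275$.

\claim{1}{Let $v\in V(G)$, let $C\subseteq N(v)$ be stable, and let $Y\subseteq M(v)$. Let $P_1,\ldots,P_k$ be the greedy pieces of $Y$ from $C$, and $p_j=\mu(P_j)$. Then $\sum_{j\ge a}p_j\le3.64\,p_a^{4/5}$ for $1\le a\le k$, and $\sum_{j\ge2}p_j\le R$.}
For every $J$, the $J$-cores are pairwise anticomplete: if $y\in D_i$ and $y'\in D_j$ were adjacent, then $v,c_i,y,y',c_j$ would induce $C_5$. So $\sum_{j\in J}\mu(D_j)^\tau\le1$ by \ref{critical}.

Fix $a$. For $s>0$, take $J=\{j\ge a: p_j\le s<2p_j\}$. We have $\mu(D_i)^\tau\ge p_i^{\tau-1}\mu(D_i)$ for $i\in J$. Each vertex of $P_i\setminus D_i$ is adjacent to some $c_j$ with $j\in J$ and $j>i$, and then $p_i^{\tau-1}\le p_j^{\tau-1}$. Hence \ref{greedy} gives
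$$I(s):=\sum_{j\in J}p_j^{\tau-1}\big(p_j-(s-p_j)\big)\le\sum_{j\in J}\mu(D_j)^\tau\le1.$$
Define
$$\kappa=\int_1^2(2-u)u^{-\tau}\,du=0.47375\ldots,\qquad
\psi(w)=\int_1^w(2-u)u^{-\tau}\,du+\kappa(2-w)w^{1-\tau}.$$
Then $\psi(1)=\psi(2)=\kappa$. Also $w^\tau\psi'(w)=(2-w)(1+\kappa(1-\tau))-\kappa w$ is decreasing, and so $\psi\ge\kappa$ on $[1,2]$. Substituting $s=up_j$ in the $j$th term, we find
$$\kappa\sum_{j\ge a}p_j\le\sum_{j\ge a}p_j\,\psi\big(\min(2,p_a/p_j)\big)
=\int_0^{p_a}I(s)s^{-\tau}\,ds+\kappa p_a^{1-\tau}I(p_a)\le\Big(\frac54+\kappa\Big)p_a^{4/5}.$$
Since $1+5/(4\kappa)<3.64$, the first statement follows. For the second we may assume $k\ge2$. By \ref{greedy}, both $\{1,2\}$-cores have size at least $|P_2|$. Thus $2p_2^\tau\le1$, so $p_2^{4/5}\le1/16$, and we apply the first statement with $a=2$. This proves (1).

\medskip
Let $f(t)=(1-t^{1/5})^5$ for $0\le t\le1$. This function is decreasing, and $\int_0^1f=1/252$.

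\claim{2}{Let $v\in V(G)$ and $R\le m\le1$. Let $A\subseteq N(v)$, where each vertex of $A$ has at least $mn$ non-neighbours in $M(v)$. Then $\mu(A)\le f(m-R)$; equivalently, $m\le R+f(\mu(A))$.}
We may assume $A\ne\emptyset$. Let $C$ be a largest stable subset of $A$, and let $Y'$ be the set of vertices of $M(v)$ with no neighbour in $C$. At least $mn$ vertices of $M(v)$ lie outside the first greedy piece of $M(v)$ from $C$, so $\mu(Y')\ge m-R$ by (1). Since $C$ is anticomplete to $Y'$, \ref{critical} gives
$$\alpha(G)\ge|C|+\alpha(G[Y'])\ge\big(\mu(A)^\tau+(m-R)^\tau\big)\alpha(G).$$
This proves (2).

\claim{3}{Every vertex $v$ satisfies $\min(\mu(N(v)),\mu(M(v)))<0.382$.}
Let $d=\mu(N(v))$ and $e=\mu(M(v))$. List the vertices of $N(v)$ in decreasing order of their number of non-neighbours in $M(v)$. By (2), the $i$th has at most $(R+f(i/n))n$ of them. So there are at most $(dR+1/252)n^2$ nonadjacent pairs between $N(v)$ and $M(v)$. The same argument in the complement shows that there are at most $(eR+1/252)n^2$ adjacent pairs. Hence $de\le R+1/126<0.2355$. But $d+e>0.999$, so if $d,e\ge0.382$ then $de\ge0.382\cdot0.617>0.2355$. This proves (3).

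\medskip
Let $L$ be the set of vertices of degree less than $0.382n$. By (3), taking complements if necessary, we may assume that $\mu(L)\ge1/2$.

\claim{4}{Every $v\in L$ satisfies $\mu((N(v)\cup\{v\})\cap L)<0.42^5$.}
Two adjacent vertices of $L$ have at least $0.236n$ common non-neighbours. Since $0.236-R>0.38^5$, (2) shows that every vertex of $L$ has at most $0.62^5n<0.1n$ neighbours in $L$. Consequently two adjacent vertices of $L$ have at least $0.3n$ common non-neighbours in $L$. Since $0.3-R>0.59^5$, a second use of (2) gives $\mu(N(v)\cap L)\le0.41^5$. As $0.41^5+1/1024<0.42^5$, this proves (4).

\medskip
Let $X_1=L$. While $X_i\ne\emptyset$, choose a vertex $u_i$ of maximum degree in $G[X_i]$. Let $A_i$ consist of $u_i$ and its neighbours in $X_i$, let $x_i=\mu(A_i)$, and let $C_i$ be a largest stable subset of $A_i$. Obtain $X_{i+1}$ from $X_i$ by deleting $A_i$ and all neighbours of members of $C_i$.

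Either $C_i=\{u_i\}$ or $C_i\subseteq N(u_i)$, and every vertex of $C_i$ has at most $x_in$ neighbours in $X_i$. So (1), with $a=1$ and $Y=X_i\setminus A_i$, and (4) give
$$\mu(X_i\setminus X_{i+1})\le x_i+3.64\,x_i^{4/5}\le(0.42^4+3.64\cdot0.42^3)\,x_i^\tau<x_i^\tau/2.$$
Since $\mu(L)\ge1/2$, it follows that $\sum_ix_i^\tau>1$. But the union of the sets $C_i$ is stable, and by \ref{critical} its size is at least $\sum_ix_i^\tau\alpha(G)>\alpha(G)$, a contradiction. This proves \ref{main1}.~\bbox

\section{Separated blockades}

Let $U,K$ be disjoint nonempty sets of vertices. A vertex {\em distinguishes} $p,p'$ if it is adjacent to exactly one of them. We call $K$ an {\em $x$-cluster for $U$} if, when $u\in U$ and $p,p'\in K$ are chosen uniformly and independently, $u$ distinguishes $p,p'$ with probability at most $x$. A blockade $(B_1,\ldots,B_k)$ disjoint from $U$ is {\em separated by $U$} if for every ordered pair $(i,j)$ of distinct indices, some vertex of $U$ is complete to $B_i$ and anticomplete to $B_j$. No induced subgraph is excluded in the following.

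\begin{thm}\label{separate}
Let $0<x\le1/2$, and let $U,B$ be disjoint nonempty sets of vertices of a graph. Then $B$ includes either an $x$-cluster for $U$ of size at least $x^{20}|B|$, or a blockade separated by $U$, of length at least $1/x$ and width at least $x^{20}|B|$.
\end{thm}
\Proof Suppose there is no such cluster, and let $w=x^{11}|B|/128$. For $S\subseteq B$, say $u\in U$ {\em splits} $S$ if it has at least $w$ neighbours and at least $w$ non-neighbours in $S$. Let $m(S)$ be the proportion of vertices of $U$ that split $S$; this cannot increase when we pass to a subset. If $|S|\ge8w/x$, then a vertex that does not split $S$ distinguishes a random pair from $S$ with probability at most $x/4$. Since $8w/x\ge x^{20}|B|$, such a set $S$ is not an $x$-cluster, and so $m(S)>x/2$.

\claim{1}{If $S\subseteq B$ and $|S|\ge32w/x$, then either some $S'\subseteq S$ satisfies $|S'|\ge|S|/4$ and $m(S')\le m(S)/2$, or for some $k\ge2$, $S$ includes a blockade separated by $U$, of length $k$ and width at least $\max(|S|/k^8,w/4)$.}
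Among the vertices that split $S$, choose $u_0$ with a median number of neighbours in $S$. The claim is unchanged if we complement all adjacencies between $U$ and $B$, so we may assume that $Y=S\setminus N(u_0)$ has size at least $|S|/2$. Let $C$ be the set of vertices that split $S$ and have at most as many neighbours in $S$ as $u_0$ does. It contains at least half of the vertices that split $S$.

If some $u\in C$ has at least $2^{-8}|S|$ neighbours in $Y$, then $u_0$ has at least that many neighbours in $S\setminus N(u)$. These two sets form the required blockade with $k=2$, because $|S|\ge64w$. So we may assume that all greedy pieces of $Y$ from $C$ have size less than $2^{-8}|S|$. Let $S'$ be obtained from $Y$ by deleting the pieces of size at least $w$. No vertex of $C$ splits $S'$, so we may assume that $|S'|<|S|/4$. Thus the deleted pieces have total size more than $|S|/4$.

For $\sigma=2^{-8}(3/4)^i$, where $i\ge0$ is an integer, put $s=\sigma|S|$, and let $J$ index the deleted pieces with size in $(3s/4,s]$. By \ref{greedy}, the $J$-cores have total size at least $\sum_{j\in J}(2|P_j|-s)\ge|J|s/2$. Each has size at most $s$, so the number $k$ of $J$-cores of size at least $s/4$ is at least $|J|/3$. If $k\ge(4/\sigma)^{1/8}$, then $k\ge2$ and $s\ge w$, and these $k$ cores form the required blockade. Otherwise the pieces indexed by $J$ have total size at most $3\cdot4^{1/8}\sigma^{7/8}|S|$. If this happens for every $i$, the deleted pieces have total size at most
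$$\frac{3\cdot4^{1/8}\cdot2^{-7}}{1-(3/4)^{7/8}}\,|S|<|S|/4,$$
a contradiction. This proves (1).

\medskip
For $S\subseteq B$ with $|S|\ge w/4$, let $\lambda(S)\ge1$ be the greatest length of a blockade in $S$ that is separated by $U$ and has width at least $w/4$. Define
$$g(S)=\frac{x^3|S|}{128\,w\,\max(m(S),x/2)^2}.$$

\claim{2}{$\lambda(S)^8\ge g(S)$ whenever $|S|\ge w/4$.}
We use induction on $|S|$. If $|S|<32w/x$ then $g(S)\le1$, so we may apply (1). In its first outcome, $|S'|\ge8w/x$, and so $x/2<m(S')\le m(S)/2$. Hence $S'\ne S$ and $g(S')\ge g(S)$, and we are done by induction. In the second outcome, each of the $k$ blocks $B_i$ satisfies $g(B_i)\ge g(S)/k^8$. Separated blockades inside the sets $B_i$ combine into one separated blockade, so $\lambda(S)\ge\sum_i\lambda(B_i)\ge g(S)^{1/8}$. This proves (2).

\medskip
Since $g(B)\ge x^{-8}$ and $w/4\ge x^{20}|B|$, the result follows from (2). This proves \ref{separate}.~\bbox

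\section{Pure blockades}

A nonempty set $S$ is {\em $x$-restricted} if $G[S]$ or its complement has maximum degree at most $x|S|$. In particular, every one-vertex set is $x$-restricted. A blockade is {\em $x$-pure} if its blocks all have the same size, and the edge-density between any two of them is at most $x$ or at least $1-x$. Its {\em pattern} is the graph on the indices of the blocks in which $i,j$ are adjacent when that density is more than $1/2$. A pair of vertices in different blocks is {\em wrong} if its adjacency disagrees with the pattern.

\begin{thm}\label{pattern}
Let $Q$ have the Erd\H{o}s-Hajnal property. There exists $a\ge1$ such that for $0<x\le1/2$, if an $x^a$-pure blockade has length at least $x^{-a}$ and its pattern is $Q$-free, then its union includes an $x$-restricted set of size at least its width.
\end{thm}
\Proof Choose $a\ge4$ so large that the pattern must have a clique or stable set of size at least $x^{-4}\ge8/x$. Let $S$ be the union of the corresponding blocks. In $G[S]$ or its complement, the average degree is at most $(x/8+x^a)|S|\le x|S|/4$. The vertices of degree at most $x|S|/2$ make up at least half of $S$, and form the required set. This proves \ref{pattern}.~\bbox

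Let $r\in V(H)$, and let $U,B\subseteq V(G)$ be disjoint and nonempty. We say $(U,B)$ is {\em $(H,r)$-free} if no copy of $H$ has $r$ in $U$ and all its other vertices in $B$. We call $(H,r)$ {\em tame} if there exists $c>0$ such that for $0<x\le1/2$ and every $(H,r)$-free pair $(U,B)$ in every graph, some subset of $B$ of size at least $x^c|B|$ is $x$-restricted or is an $x$-cluster for $U$. If $|H|=1$ this holds vacuously.

Clusters give pure blockades by an averaging argument, of the kind used in regularity lemmas for graphs of bounded VC-dimension.

\begin{thm}\label{average}
Let $(H,r)$ be tame. There exists $d>0$ with the following property. Let $0<x\le1/2$ and $\ell=\lceil1/x\rceil$. Let $(B_1,\ldots,B_\ell)$ be a blockade of width $w$, such that $(B_i,B_j)$ is $(H,r)$-free for all distinct $i,j$. Then its union includes either an $x$-restricted set of size at least $x^dw$, or an $x$-pure blockade of length $\ell$ and width at least $x^dw$.
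\end{thm}
\Proof Let $c$ be as in the definition of tameness, and put $d=8(c+1)$ and $\eta=x^8$. We may assume that every block has size $w$, and that the first outcome fails. Let $U_i$ be the union of the blocks other than $B_i$; then $(U_i,B_i)$ is $(H,r)$-free.

By tameness, every subset of $B_i$ of size at least $\eta w$ includes an $\eta$-cluster for $U_i$ of size at least $q=\lceil\eta^{c+1}w\rceil$. It includes one of size exactly $q$, since passing to a random $q$-subset does not increase the expected probability of distinguishing. So $B_i$ can be partitioned into $\eta$-clusters for $U_i$ of size $q$ and a remainder of size less than $\eta w$.

Independently for each $i$, choose a part $K_i$ of this partition with probability proportional to its size, and choose $p_i,p_i'\in K_i$ uniformly and independently. Each of $p_i,p_i'$ is uniform in $B_i$. So for $i\ne j$, the vertex $p_j$ distinguishes $p_i,p_i'$ with probability at most $\eta+(\ell-1)\eta=\ell\eta$. Similarly $p_i'$ distinguishes $p_j,p_j'$ with probability at most $\ell\eta$. Hence, with probability at least $1-2\ell\eta$, the pairs $p_ip_j$ and $p_i'p_j'$ are both edges or both non-edges.

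Given $K_i,K_j$, with edge-density $\delta$ between them, these two pairs differ with probability $2\delta(1-\delta)\ge\min(\delta,1-\delta)$. So $x<\delta<1-x$ with probability at most $2\ell\eta/x$. Thus the probability that some $K_i$ is a remainder, or that some pair has such a density, is at most $\ell\eta+\ell^3\eta/x$. This is less than $1$, because $\ell\le x^{-2}$. So for some choice, $(K_1,\ldots,K_\ell)$ is $x$-pure with width $q$. This proves \ref{average}.~\bbox

\begin{thm}\label{extend}
Let $(H,r)$ be tame, where $H$ has the Erd\H{o}s-Hajnal property. Let $H'$ be obtained from $H$ by adding a vertex $r'$ whose only neighbour, or only non-neighbour, is $r$. Then $(H',r')$ is tame.
\end{thm}
\Proof Let $a$ satisfy \ref{pattern} for $H$, and let $d$ satisfy \ref{average}. Choose $b\ge a+2$ with $2^{b-2}>8|H|^2$. We show that $c=b(d+20)$ works. Let $(U,B)$ be $(H',r')$-free, let $0<x\le1/2$, and put $\xi=x^b$ and $\ell=\lceil1/\xi\rceil$.

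By \ref{separate} with $\xi$, we may assume that $B$ includes a blockade $(B_1,\ldots,B_\ell)$ separated by $U$, of width at least $\xi^{20}|B|$. For $i\ne j$, one vertex of $U$ is complete to $B_i$ and anticomplete to $B_j$, and another is anticomplete to $B_i$ and complete to $B_j$. One of these two would extend any copy of $H$ with $r$ in $B_i$ and the rest in $B_j$ to a copy of $H'$. So $(B_i,B_j)$ is $(H,r)$-free. By \ref{average}, we may therefore assume that $B$ includes a $\xi$-pure blockade $(K_1,\ldots,K_\ell)$ of width $q\ge x^c|B|$.

For $u\in U$, let $I(u)$ be the set of $i$ such that $u$ has at least $xq/4$ neighbours and at least $xq/4$ non-neighbours in $K_i$. The pattern is $H$-free on $I(u)$. For suppose it contains a copy of $H$ there. In each corresponding block choose a random neighbour or a random non-neighbour of $u$, as prescribed by the adjacency to $r'$ in $H'$. Each chosen pair is wrong with probability at most $16\xi/x^2$. Since $8|H|^2\xi/x^2<1$, some choice has no wrong pair, and together with $u$ it gives a forbidden copy of $H'$.

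If $|I(u)|\ge x\ell/2\ge x^{-a}$ for some $u$, then \ref{pattern} gives an $x$-restricted set of size at least $q$. Otherwise some $i$ belongs to $I(u)$ for at most $x|U|/2$ vertices $u$. Every other vertex of $U$ distinguishes a random pair from $K_i$ with probability at most $x/2$, and so $K_i$ is an $x$-cluster for $U$. This proves \ref{extend}.~\bbox

If $H$ is a chain with vertices $v_1,\ldots,v_h$ in order, let $H_i=H[\{v_1,\ldots,v_i\}]$, which is also a chain. We deduce:

\begin{thm}\label{pure}
Let $H$ be a chain with $h$ vertices, such that $H_1,\ldots,H_{h-1}$ have the Erd\H{o}s-Hajnal property. There exists $d>0$ such that for $0<x\le1/2$, every non-null $H$-free graph $G$ has either an $x$-restricted set of size at least $x^d|G|$, or an $x$-pure blockade of length at least $1/x$ and width at least $x^d|G|$.
\end{thm}
\Proof By \ref{extend} and induction, each $(H_i,v_i)$ is tame. Let $\ell=\lceil1/x\rceil$. If $|G|<\ell$, a single vertex gives the first outcome, provided $d\ge2$. Otherwise apply \ref{average} to any $\ell$ disjoint sets of size $\lfloor|G|/\ell\rfloor\ge x^3|G|$. This proves \ref{pure}.~\bbox

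\section{Lifts}

To {\em substitute} $Q$ for a vertex $u$ of $P$ is to replace $u$ by a copy of $Q$ whose vertices all have the same neighbours outside the copy as $u$ had. We need the theorem of Alon, Pach and Solymosi~\cite{aps}:

\begin{thm}\label{aps}
If $P,Q$ have the Erd\H{o}s-Hajnal property, then so does the graph obtained by substituting $Q$ for a vertex of $P$.
\end{thm}

Let $P[Q]$ be obtained by substituting $Q$ for every vertex of $P$, and call these copies of $Q$ its {\em fibres}. The next statement is essentially from~\cite{hzz}.

\begin{thm}\label{ramsey}
If $P,Q$ have the Erd\H{o}s-Hajnal property, there is a graph $F$ with the same property such that for every 2-colouring of the pairs of vertices of $F$, there is a copy of $P[Q]$ in $F$ in which the colour is constant between each two fibres.
\end{thm}
\Proof Let $Q^1=Q$ and $Q^{m+1}=Q[Q^m]$. Every $m$-colouring of the vertices of $Q^m$ has a monochromatic copy of $Q$. Indeed, either some fibre misses a colour and we use induction, or we can pick a vertex of the first colour from each fibre.

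Let $V(P)=\{1,\ldots,p\}$. For $i=p,\ldots,1$ in turn, let $F_i=Q^{m_i}$, where $\log_2m_i=i-1+\sum_{j>i}|F_j|$. Obtain $F$ from $P$ by substituting $F_i$ for each $i$; it has the Erd\H{o}s-Hajnal property by \ref{aps}. Given a colouring of pairs, choose copies $W_i$ of $Q$ in $F_i$ for $i=1,\ldots,p$ as follows. Label each $u\in F_i$ by the colours of the pairs joining $u$ to all vertices of $F_{i+1},\ldots,F_p$ and to one fixed vertex of each of $W_1,\ldots,W_{i-1}$. There are at most $m_i$ labels, so we can choose $W_i$ with constant label. Then the colour is constant between each two of $W_1,\ldots,W_p$. This proves \ref{ramsey}.~\bbox

Following~\cite{hzz}, a {\em lift} of $Q$ is a graph with distinct vertices $v$ and $z_i,b_i$ $(i\in V(Q))$, such that:
\begin{itemize}
\item $v$ is adjacent to every $z_i$ and to no $b_i$;
\item if $i,j$ are distinct and nonadjacent, then $\{z_i,b_i\}$ is anticomplete to $\{z_j,b_j\}$; and
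\item if $i,j$ are adjacent, then $z_iz_j$, $z_ib_j$ and $b_iz_j$ are edges ($b_ib_j$ may or may not be an edge).
\end{itemize}
The pairs $z_ib_i$ are unconstrained. An {\em $a$-arm} is an induced path consisting of a $z$-vertex followed by $a$ $b$-vertices.

\begin{thm}\label{lift}
Let $H$ be a chain with vertices $v_1,\ldots,v_h$ in order, where $v_{h-1}$ is the only neighbour of $v_h$, and $H_1,\ldots,H_{h-1}$ have the Erd\H{o}s-Hajnal property. Then there is a graph $Q$ with the Erd\H{o}s-Hajnal property such that every lift of $Q$ contains a copy of $H$.
\end{thm}
\Proof Choose $k\ge1$ minimum such that for all $j>k$, the only earlier neighbour of $v_j$ is $v_{j-1}$. Then $k<h$, and $v_k$ has at most one earlier non-neighbour.

\claim{1}{For $0\le a\le h-k-1$, there is a graph $Q_a$ with the Erd\H{o}s-Hajnal property such that every $H$-free lift of $Q_a$ has an $a$-arm.}
Let $Q_0$ have one vertex. Given $Q_a$ with $a\le h-k-2$, let $Q_{a+1}$ be given by \ref{ramsey} for $H_{h-1}$ and $Q_a$. Take an $H$-free lift of $Q_{a+1}$, and colour each pair $ij$ according to whether $b_ib_j$ is an edge. We obtain fibres $W_1,\ldots,W_{h-1}$, corresponding to $v_1,\ldots,v_{h-1}$, such that the $b$-vertices of any two fibres are complete or anticomplete to each other. Each fibre, with $v$, gives a lift of $Q_a$, and so carries an $a$-arm.

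Suppose that for some $j$ with $h-a\le j\le h-1$, the $b$-vertices of $W_j$ are anticomplete to those of $W_{j-1}$. Represent $v_j,\ldots,v_h$ by an $(h-j)$-arm in $W_j$, with $v_j$ as its $z$-vertex. Represent $v_{j-1}$ by a $b$-vertex of $W_{j-1}$, and each $v_i$ with $i\le j-2$ by a $z$-vertex of $W_i$. The representative of $v_{j-1}$ is adjacent to just the first vertex of the arm. The other representatives have no neighbour in the arm, since $j>k$. This gives a copy of $H$, a contradiction.

So there is no such $j$. Since $h-a-2\ge k$, a $z$-vertex of $W_{h-a-2}$ followed by one $b$-vertex from each of $W_{h-a-1},\ldots,W_{h-1}$ is an $(a+1)$-arm. This proves (1).

\medskip
Let $Q$ be the disjoint union of $Q_{h-k-1}$ and $H_{k-1}$, the latter being null if $k=1$. It has the Erd\H{o}s-Hajnal property by \ref{aps}. In an $H$-free lift of $Q$, represent $v_k$ by $v$, and $v_{k+1},\ldots,v_h$ by an $(h-k-1)$-arm in the first part. In the second part, represent each $v_i$ with $i<k$ by its $z$-vertex if $v_i$ is adjacent to $v_k$, and by its $b$-vertex otherwise. At most one $b$-vertex is used in the second part, so this is a copy of $H$, a contradiction. This proves \ref{lift}.~\bbox

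\section{The proof of \ref{main2}}

We use two more results. The first is due to R\"odl~\cite{rodl}, and the second to Buci\'c, Fox and Pham~\cite{bfp}.

\begin{thm}\label{rodl}
For every graph $H$ and $y>0$ there exists $\delta>0$ such that every non-null $H$-free graph $G$ has a $y$-restricted set of size at least $\delta|G|$.
\end{thm}

\begin{thm}\label{viral}
If $F$ has the Erd\H{o}s-Hajnal property, there exists $d\ge1$ such that for $0<x\le1/2$, every graph $G$ with fewer than $(x^d|G|)^{|F|}$ copies of $F$ has an $x$-restricted set of size at least $x^d|G|$.
\end{thm}

Graphs with at most two vertices have the Erd\H{o}s-Hajnal property. So by induction it suffices to prove \ref{main2} for a chain $H$, with vertices $v_1,\ldots,v_h$ in order, such that $h\ge3$ and $H_1,\ldots,H_{h-1}$ have the property. The complement of a chain is a chain, so we may assume that $v_{h-1}$ is the only neighbour of $v_h$. We fix such an $H$ throughout this section. The next statement is the ``leaf'' argument of~\cite{nss4}, in a form close to that in~\cite{nguyen}.

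\begin{thm}\label{leaf}
There exists $c\ge1$ with the following property. Let $0<x\le1/2$, and let $(B_1,\ldots,B_\ell)$ be a blockade of width at least $w$ in an $H$-free graph. Let $\Sigma$ be a set of pairs of indices, such that whenever $\{i,j\}\in\Sigma$, every vertex of $B_i$ has at most $|B_j|/(2h\ell)$ neighbours in $B_j$. Then either there is an $x$-restricted set of size at least $x^cw$, or there are sets $D_i\subseteq B_i$ of size at least $x^cw$ such that $D_i$ is anticomplete to $D_j$ for all $\{i,j\}\in\Sigma$.
\end{thm}
\Proof Let $d$ satisfy \ref{viral} for $H_{h-1}$, put $c=d(h-1)+1$, and suppose that the first outcome fails. We choose $D_1,\ldots,D_\ell$ in turn, each time deleting at most $|B_j|/(2\ell)$ vertices from each later block $B_j$.

When we reach $i$, the remaining part $B_i'$ of $B_i$ has size at least $w/2$. By \ref{viral}, it contains at least $(x^d|B_i'|)^{h-1}$ copies of $H_{h-1}$. So some copy $\varphi$ of $H_{h-2}$ in $B_i'$ extends to such a copy in at least $x^{d(h-1)}|B_i'|\ge x^cw$ ways. Let $D_i$ be the set of images of $v_{h-1}$ in these extensions. For each $j>i$ with $\{i,j\}\in\Sigma$, delete from $B_j$ all neighbours of the image of $\varphi$. No remaining vertex of $B_j$ has a neighbour in $D_i$, since that would complete a copy of $H$. This proves \ref{leaf}.~\bbox

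\begin{thm}\label{step}
There exists $b\ge1$ such that the following holds for $0<y\le y_0=(16h)^{-2}$. If $G$ is $H$-free and $V(G)$ is $y$-restricted, then $G$ has either a $y^2$-restricted set of size at least $y^b|G|$, or a complete or anticomplete blockade of length at least $y^{-1/4}$ and width at least $y^b|G|$.
\end{thm}
\Proof Let $Q$ satisfy \ref{lift}, and let $a$ satisfy \ref{pattern} for $Q$. Let $d$ and $c$ satisfy \ref{pure} and \ref{leaf} respectively. Put $\ell=\lceil y^{-2a-1}\rceil$, $\xi=y^e$ and $\delta=2\sqrt\xi\,y^{-2c}$, where the constant $e\ge2$ is so large that for all $y\le y_0$,
$$4h\ell\sqrt\xi\le1\qquad\mbox{and}\qquad\delta\le\min\big(y^{2a},1/(8|Q|)\big).$$
Let $b=2c+ed+2$ and $n=|G|$, and suppose that the first outcome fails. In particular, $n>y^{-b}$.

Suppose first that $G$ has maximum degree at most $yn$. Let $k=\lceil y^{-1/4}\rceil$, and take $k$ disjoint sets of size $\lfloor n/k\rfloor\ge n/(2k)\ge yn$. Since $4hk^2y\le1$, we may apply \ref{leaf} to them, with $x=y^2$ and with $\Sigma$ the set of all pairs. This gives the required anticomplete blockade. So we may assume that every vertex has at most $yn$ non-neighbours.

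\claim{1}{Every $S\subseteq V(G)$ with $|S|\ge n/2$ includes a blockade $(D_1,\ldots,D_\ell)$, with blocks of the same size $q\ge y^bn$, such that for all distinct $i,j$, either $D_i,D_j$ are anticomplete, or each vertex of either has at most $\delta q$ non-neighbours in the other.}
By \ref{pure}, $S$ includes a $\xi$-pure blockade of length $\ell$ and width $m\ge\xi^dn/2$. From each block, delete every vertex that is in more than $\sqrt\xi\,m$ wrong pairs with some one other block. Each block loses at most $\ell\sqrt\xi\,m\le m/2$ vertices. Since $2\sqrt\xi\le1/(2h\ell)$, we may apply \ref{leaf} to what remains, with $x=y^2$ and with $\Sigma$ the set of non-edges of the pattern. Shrink the resulting sets to size $q=\lceil y^{2c}m/2\rceil$. Then $q\ge y^bn$ and $\sqrt\xi\,m\le\delta q$. This proves (1).

\claim{2}{Every $S\subseteq V(G)$ with $|S|\ge n/2$ has a subset $X$ with $y^bn\le|X|\le yn$, such that at most $3yn$ vertices outside $X$ are not complete to $X$.}
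Take the blockade of (1); it is $y^{2a}$-pure. For $v\in V(G)$, let $I(v)$ be the set of $i$ such that $v\notin D_i$, and $v$ has at least $q/2$ neighbours and at least one non-neighbour in $D_i$.

Suppose that the pattern contains a copy of $Q$ within $I(v)$. For each index $i$ of this copy, choose a non-neighbour $b_i\in D_i$ of $v$. Then choose neighbours $z_i\in D_i$ of $v$ one at a time, making $z_i$ adjacent to all previously chosen vertices in blocks adjacent to $i$ in the pattern. This is possible because at most $2|Q|\delta q\le q/4$ vertices of $D_i$ are excluded. We have found a lift of $Q$, and so a copy of $H$, a contradiction.

Thus the pattern is $Q$-free on $I(v)$, and \ref{pattern} with $x=y^2$ shows that $|I(v)|<y^{-2a}\le y\ell$. So some $i$ belongs to $I(v)$ for at most $yn$ vertices $v$. Any other vertex outside $D_i$ that is not complete to $D_i$ has more than $q/2$ non-neighbours in $D_i$. There are at most $2yn$ such vertices, since each vertex of $D_i$ has at most $yn$ non-neighbours. As $q\le n/\ell\le yn$, we may take $X=D_i$. This proves (2).

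\medskip
Let $S_1=V(G)$. While $|S_j|\ge n/2$, choose $X_j\subseteq S_j$ as in (2), and let $S_{j+1}$ be the set of vertices in $S_j\setminus X_j$ complete to $X_j$. Each step removes at most $4yn$ vertices, so the sets $X_j$ form a complete blockade of length at least $1/(8y)\ge y^{-1/4}$. This proves \ref{step}.~\bbox

\noindent{\bf Proof of \ref{main2}.}\ \ Let $b,y_0$ be as in \ref{step}. By \ref{rodl}, increasing $b$ if necessary, we may assume that every non-null $H$-free graph $G$ has a $y_0$-restricted set of size at least $y_0^b|G|$. Choose $0<\tau\le1/(9b)$ with $2^{1/(2\tau)}\ge2y_0^{-b}$. It suffices to show that no $H$-free graph is $\tau$-critical. Suppose that $G$ is one, and let $n=|G|$. Then $n^\tau>\alpha(G)\omega(G)\ge2$.

We claim that for each $y$ in the sequence $y_0,y_0^2,y_0^4,\ldots$ there is a $y$-restricted set $S$ with $|S|\ge y^bn$. This holds for $y_0$. Given such a set $S$ for $y$, apply \ref{step} to $G[S]$. The second outcome would contradict \ref{critical}, since $y^{-1/4}y^{2b\tau}>1$. So the first outcome holds, and gives the claim for $y^2$.

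Take the first $y$ in the sequence with $y\le n^{-\tau}/2$. Then $y\ge y_0n^{-2\tau}$, and so the corresponding set $S$ satisfies
$$|S|\ge y_0^b\,n^{1-2b\tau}\ge y_0^b\,n^{1/2}\,n^\tau\ge2n^\tau.$$
Choosing vertices greedily, we find a clique or stable set in $S$ of size at least $|S|/(y|S|+1)\ge n^\tau$. This contradicts $\alpha(G)\omega(G)<n^\tau$, and proves \ref{main2}.~\bbox

\end{document}
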